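\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\q{\mathfrak{q}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\ol{\overline}
\def\wh{\widehat}
\def\wt{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
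\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}

\title[Torsion in congruence covers]{Torsion in the homology of congruence covers of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a hyperbolic manifold of finite volume and odd dimension $n\geq 3$. For any finite abelian group $A$, we construct a congruence cover $M'$ of $M$ such that $A$ embeds in $H_i(M',\Z)$ for every odd $i\leq n-2$. We make no assumption of arithmeticity or subgroup separability. This extends to all odd dimensions, and to congruence covers, the existence of virtual torsion proved for $n=3$ by Sun and by Chu and Groves. There are similar results for closed arithmetic hyperbolic manifolds of even dimension $n\ge 4$, and for closed quotients of irreducible symmetric spaces of deficiency one. The torsion is found by reducing a class in algebraic $K$-theory modulo suitable auxiliary primes.
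\end{abstract}
\maketitle

\section{Introduction}

\subsection{Torsion in covers of 3-manifolds}
Let $M$ be a hyperbolic 3-manifold of finite volume. Aschenbrenner, Friedl, and Wilton \cite{afw} asked whether some finite cover of $M$ has torsion in its first homology. Sun \cite{sun} answered this for closed $M$, and Chu and Groves \cite{cg} extended his theorem to the cusped case (see also \cite{fh}): every finite abelian group is a direct summand of $H_1(M',\Z)$ for some finite cover $M'$. Both proofs immerse in $M$ a 2-complex built from almost geodesic surfaces, and then use the virtual retractions supplied by the work of Agol and Wise.

Torsion does not appear automatically in covers. An orientable surface has none, and Guo \cite{guo} has found a cofinal tower of hyperbolic link complements, which have none either.

\subsection{Congruence covers and higher dimensions}
This construction leaves two questions open.

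The first concerns congruence covers. Bergeron and Venkatesh \cite{bv} conjecture that torsion grows exponentially in congruence towers of closed arithmetic manifolds $\Gamma\backslash G(\R)/K$ when the \textbf{deficiency} $\rank G-\rank K$ equals $1$. They prove exponential growth for strongly acyclic coefficients, a condition which excludes $\Z$. A cover obtained from a virtual retraction need not be a congruence cover, so Sun's theorem does not even show that torsion is unbounded among congruence covers.

The second concerns dimensions $n>3$. For closed arithmetic manifolds of simplest type, torsion in $H_1$ can be imported from a totally geodesic 3-manifold using the retractions of \cite{bhw}. For a general hyperbolic manifold no such retractions are known. As far as we know, it was open in every dimension $n>3$ whether each closed orientable hyperbolic $n$-manifold has a finite cover with torsion in $H_1$.

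We answer both questions in all odd dimensions.

\subsection{Auxiliary primes}
Suppose that $M=\Gamma\backslash\HH^3$ is closed, with $\Gamma\subset\SL_2(R)$ for a ring of $S$-integers $R$. For a prime $\q$ of norm $q$, the subgroup $\Gamma_0(\q)$ has a character with values in $\F_\q^\times$, hence a class $s\in H^1(\Gamma_0(\q),\Z/(q-1))$. This is a congruence class in the sense of \cite{cv}. Its Bockstein $t\in H^2(\Gamma_0(\q),\Z)$ is a torsion class, but $t$ vanishes if $s$ lifts to an integral class. For surfaces this always happens.

We rule it out by computing $s\cup t$. Its value on the fundamental class is, up to an explicit factor, the value at $\Frob_\q$ of a Galois cocycle which does not depend on $\q$. The cocycle is non-zero because $M$ has non-zero volume. The \v Cebotarev theorem then supplies primes for which $t$ has large order.

Choosing primes at which a given cocycle does not vanish is a basic step in the methods of Taylor and Wiles \cite{tw} and of Ramakrishna \cite{ram}. The closest earlier argument that we know is due to Venkatesh \cite{ven}. For inner forms of $\SL_n$ over an imaginary quadratic field and large $p$, he uses $K$-theory and primes of this kind to show that the cohomology with trivial Hecke eigensystem is generated by derived Hecke operators. Reductions of $K_3$ modulo primes are also used in \cite{cgz}. The $K$-theory class of a hyperbolic manifold was studied by Goncharov \cite{gon}, and in dimension 3 by Neumann and Yang \cite{ny}.

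\subsection{Torsion in odd dimensions}
By rigidity, congruence covers make sense whether or not $M$ is arithmetic (Definition \ref{d-cong}). Our main theorem is:

\begin{thm}\label{mainthm}
Let $M$ be a hyperbolic manifold of finite volume and odd dimension $n\geq3$, and let $A$ be a finite abelian group. Then there is a congruence cover $M'\to M$ such that $A$ embeds in $H_i(M',\Z)$ for every odd $i$ with $1\leq i\leq n-2$.

Further, there is an integer $D\geq 1$, depending only on $M$, such that if $A$ is cyclic of order prime to $D$, then $M'$ can be chosen so that $A$ is a direct summand of each of these groups.
\end{thm}

See Section \ref{s-symm} for the proof. For closed 3-manifolds we also show that the torsion at level $\Gamma_0(\q)$ tends to infinity along a set of primes $\q$ of density one (Theorem \ref{t-sl2}). The method applies to other locally symmetric spaces as well. The following is proven as Corollaries \ref{c-def} and \ref{c-even}.

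\begin{thm}\label{t-example}
Let $M$ be a closed manifold of dimension $n$, and $A$ a finite abelian group.
\begin{enumerate}
\item If $M$ is a quotient of an irreducible symmetric space of non-compact type and deficiency $1$, then for some congruence cover $M'$, the group $A$ embeds in $H_i(M',\Z)$ for every odd $i\leq n-2$.
\item If $n\geq4$ is even and $M$ is hyperbolic with an immersed closed totally geodesic hypersurface (for example, if $M$ is arithmetic), then for some congruence cover $M'$, the group $A$ embeds in $H_i(M',\Z)$ for every $i$ with $1\leq i\leq n-2$.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not obtain the growth rate predicted in \cite{bv}, and Theorem \ref{mainthm} says nothing about even $i$. In dimension 3, the covers of \cite{sun} and \cite{cg} realize every $A$ as a direct summand, whereas our congruence covers in general realize it only as a subgroup.
\end{rmk}

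\subsection{Organization}
Section \ref{s-notation} fixes notation. Section \ref{s-reg} compares the Borel and \'etale regulators, and computes the latter over a finite field. Section \ref{s-primes} chooses the auxiliary primes. Section \ref{s-sl2} treats closed 3-manifolds at level $\Gamma_0(\q)$. Section \ref{s-general} proves an axiomatized version of the main theorem, and Section \ref{s-symm} checks the axioms for locally symmetric spaces. Section \ref{s-example} proves Theorem \ref{t-example}.

\section{Basic notation}\label{s-notation}

Homology and cohomology have coefficients in $\Z$ unless we say otherwise, and groups are regarded as discrete when we take their homology. For a finite complex $Y$, the torsion subgroups of $H^{i+1}(Y)$ and $H_i(Y)$ are isomorphic, so we will work with cohomology.

Throughout, $F\subset\C$ is a number field and $R$ is its ring of $S$-integers for a finite set $S$. We assume $\sqrt{-1}\in F$; this is used only for $p=2$. The absolute Galois group of a field $L$ is $\Gal_L$, and $\kappa:\Gal_F\to\wh\Z^\times$ is the cyclotomic character. A prime $\q$ of $R$ has residue field $\F_\q$, of order $q$. We write $v_p$ for the $p$-adic valuation. The letter $m$ denotes an integer $\geq1$, and for a given prime $p$ we put
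\[ W_k=\mu_{p^k}^{\otimes(m+1)}. \]

Let $X\neq\HH^2$ be an irreducible symmetric space of non-compact type. Write $X=G(\R)/K$, where $G$ is a simply connected semisimple $\Q$-group and $G(\R)$ has no compact factor. Let $M$ be a manifold of finite volume covered by $X$, assumed closed unless $X=\HH^n$. Let $\wt\Gamma\subset G(\R)$ be the group of elements which act on $X$ as deck transformations. By the rigidity theorems of Weil and of Garland and Raghunathan, we may conjugate so that $\wt\Gamma\subset G(\ol\Q\cap\R)$; see \cite[Ch.~VII]{rag}, \cite{gr}, and \cite[Ch.~3]{mr}. Since $\wt\Gamma$ is finitely generated, an algebraic representation $G\to\GL_N$ over $\ol\Q$ maps it into $\GL_N(R)$ for some $F$ and $R$.

\begin{defn}\label{d-cong}
A subgroup of $\wt\Gamma$ is a \textbf{congruence subgroup} if it contains a finite intersection of kernels of such representations modulo non-zero ideals. The corresponding covers of $M$ are its \textbf{congruence covers}.
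\end{defn}

If $M$ is a congruence arithmetic manifold, then these are congruence manifolds in the usual sense. All congruence covers are orientable, since $G(\R)$ is connected.

\begin{lem}\label{l-neat}
There is a torsion-free congruence subgroup $\Gamma\subset\wt\Gamma$ whose cusp stabilizers are unipotent.
\end{lem}
\begin{proof}
Take a faithful representation $\wt\Gamma\to\GL_N(R)$ as above. Only finitely many roots of unity are eigenvalues of elements of $\GL_N(F)$. Choose $\q$ prime to their orders, and let $\Gamma$ be the kernel modulo $\q$. Then an element of $\Gamma$ whose eigenvalues are all roots of unity is unipotent. This applies to torsion elements and, by Bieberbach's theorem, to elements fixing a cusp.
\end{proof}

\section{Regulators}\label{s-reg}

\subsection{Introduction}
A class $z\in H_{2m+1}(\GL_N(R))$ has a real invariant, which generalizes volume, and an invariant in Galois cohomology. We recall both, and show that if the first is non-zero then so is the second.

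\subsection{The Borel regulator}
The tangent space to $\GL_N(\C)/U(N)$ at the base point consists of Hermitian matrices. The formula
\begin{equation}\label{e-omega}
\omega(\xi_1,\dots,\xi_{2m+1})=(\sqrt{-1})^{m}\sum_{\pi\in S_{2m+1}}\sgn(\pi)\tr(\xi_{\pi(1)}\cdots\xi_{\pi(2m+1)})
\end{equation}
defines a real, invariant, closed form on this contractible space. It gives the Borel class in $H^{2m+1}(\GL_N(\C),\R)$; see \cite{borel}. Pairing with this class gives
\[ \reg:H_{2m+1}(\GL_N(R))\to\R. \]
Concretely, let $Z$ be a finite complex, $\rho:\pi_1Z\to\GL_N(R)$ a representation, and $w\in H_{2m+1}(Z)$. Then $\reg(\rho_*w)$ is the integral over $w$ of the pullback of $\omega$ by any piecewise smooth equivariant map from the universal cover of $Z$. The Borel class is compatible with increasing $N$, and additive in direct sums of representations.

\subsection{The \'etale regulator}
Let $B$ be a $\Z[1/p]$-algebra, $\Lambda$ a group, and $\rho:\Lambda\to\GL_N(B)$ a representation. Grothendieck \cite{gro} defines Chern classes
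\[ c_i(\rho)\in H^{2i}(\Spec B,\Lambda;\mu_{p^k}^{\otimes i}) \]
in equivariant \'etale cohomology, with $\Lambda$ acting trivially on $\Spec B$. They are functorial in $B$ and $\Lambda$, compatible as $k$ varies, and satisfy the Whitney formula. For a character, $c_1$ is the Kummer boundary. See also \cite{sou1} and \cite[V.11]{wei}.

Let $\psi(\rho)$ be the $(m+1)$st Newton polynomial in the $c_i(\rho)$. Then:
\begin{enumerate}
\item $\psi$ is additive in short exact sequences;
\item $\psi(\chi)=c_1(\chi)^{m+1}$ for a character $\chi$;
\item $\psi=(-1)^m(m+1)c_{m+1}+(\text{products of Chern classes of positive degree})$.
\end{enumerate}
Equivariant cohomology is the cohomology of the classifying space of $\Lambda$ with coefficients in the complex $R\Gamma(\Spec B,\mu_{p^k}^{\otimes i})$. We may therefore take slant products with homology classes of $\Lambda$. The class $\psi$ of the identity representation gives in this way
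\[ \nu_k:H_{2m+1}(\GL_N(B))\to H^1(\Spec B,W_k). \]
This map is functorial in $B$, and it extends linearly to $\Z_{(p)}$-coefficients.

\subsection{Finite fields}
Suppose that $p^k\mid q-1$. Fix a generator $\zeta$ of $\F_\q^\times$, and use $\zeta^{(q-1)/p^k}$ to identify $\mu_{p^k}$ and $W_k$ with $\Z/p^k$. Evaluation at Frobenius identifies $H^1(\F_\q,W_k)$ with $\Z/p^k$. Write a character $\chi:\Lambda\to\F_\q^\times$ as $\zeta^{s_\chi}$, so that
\[ s_\chi\in H^1(\Lambda,\Z/(q-1)), \]
and let $t_\chi\in H^2(\Lambda,\Z)$ be the Bockstein of $s_\chi$. Notice that $(q-1)t_\chi=0$.

\begin{lem}\label{l-local}
Let $\rho:\Lambda\to\GL_N(\F_\q)$ be a successive extension of characters $\chi_1,\dots,\chi_N$, and let $w\in H_{2m+1}(\Lambda,\Z_{(p)})$. Then, in $\Z/p^k$,
\[ \nu_k(\rho_*w)=\pm(m+1)\sum_{i=1}^N\langle s_{\chi_i}\cup t_{\chi_i}^m,w\rangle. \]
In particular, for some $i$ the order of $\langle s_{\chi_i}\cup t_{\chi_i}^m,w\rangle$ is at least that of $\nu_k(\rho_*w)$.
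\end{lem}
\begin{proof}
By additivity we may assume that $\rho=\chi$. Over $\F_\q$, equivariant cohomology is the cohomology of $\Gal_{\F_\q}\times\Lambda$. Choose $\eta\in\ol\F_\q$ with $\eta^{p^k}=\zeta$, and a function $\wt s:\Lambda\to\Z$ lifting $s_\chi$. The class $t_\chi$ is represented by
\[ t(g,h)=\frac{\wt s(g)+\wt s(h)-\wt s(gh)}{q-1}. \]
The Kummer boundary of $\chi$ is the coboundary of the cochain $\eta^{\wt s}$, namely
\[ \big((\sigma,g),(\sigma',h)\big)\mapsto(\sigma\eta/\eta)^{\wt s(h)}\,\eta^{(q-1)t(g,h)}. \]
Now $\Frob(\eta)/\eta=\eta^{q-1}$ is our chosen generator of $\mu_{p^k}$. Hence
\[ c_1(\chi)=\pm(\epsilon\cup s_\chi+t_\chi), \]
where $\epsilon\in H^1(\F_\q,\Z/p^k)$ sends Frobenius to $1$. We have $\epsilon\cup\epsilon=0$, because $\F_\q$ has cohomological dimension $1$. Therefore
\[ c_1(\chi)^{m+1}=\pm\big(t_\chi^{m+1}+(m+1)\,\epsilon\cup s_\chi\cup t_\chi^m\big). \]
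Only the second term has degree $2m+1$ in $\Lambda$, and taking the slant product with $w$ gives the formula.
\end{proof}

\subsection{Number fields}
Soul\'e's Chern class map
\begin{equation}\label{e-soule}
c_{m+1,1}:K_{2m+1}(R)\otimes\Z_p\to H^1(\Spec R[1/p],\Z_p(m+1))
\end{equation}
is the Hurewicz map followed by the slant product with $c_{m+1}$. We use the following results of Quillen \cite{qui}, Soul\'e \cite{sou1}, \cite{sou2}, and Dwyer and Friedlander \cite{df}; see also \cite[VI.8]{wei}.

\begin{thm}\label{t-soule}
The group $K_{2m+1}(R)$ is finitely generated. The map \eqref{e-soule} has finite kernel and cokernel for every $p$, and it is an isomorphism for all but finitely many $p$.
\end{thm}

\begin{prop}\label{p-global}
Let $z\in H_{2m+1}(\GL_N(R))$ satisfy $\reg(z)\neq0$. Then there are integers $e_p\geq0$, almost all zero, with the following property. For all $p$ and $k$, the restriction of $\nu_k(z)$ to $\Gal_{F(\mu_\infty)}$ is a homomorphism to $W_k$ whose image has order at least $p^{k-e_p}$.
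\end{prop}
\begin{proof}
Block sum makes $B\GL(R)^+$ an $H$-space. By the theorem of Milnor and Moore \cite{mm}, the algebra $H_*(\GL(R),\Q)$ is generated by the image of the Hurewicz map $h$. So for some integer $a\geq1$ and some $x\in K_{2m+1}(R)$,
\[ az=h(x)+\sum_iy_i\cdot y_i'\quad\text{in }H_{2m+1}(\GL(R)), \]
where all $y_i$ and $y'_i$ have positive degree. An additive class pulls back under block sum to the sum of its pullbacks by the two projections, and both projections kill $y_i\times y_i'$. Thus $\reg$ and $\nu_k$ vanish on each $y_i\cdot y_i'$. In particular $\reg(h(x))\neq0$, so $x$ has infinite order.

Chern classes of positive degree vanish at the base point, and on a sphere the product of two such classes is zero. Property (3) of $\psi$ therefore shows that $\nu(z)=\varprojlim\nu_k(z)$ satisfies
\[ a\,\nu(z)=(-1)^m(m+1)\,c_{m+1,1}(x) \]
in $H:=H^1(\Spec R[1/p],\Z_p(m+1))$. Fix a homomorphism $K_{2m+1}(R)\to\Z$ which is non-zero on $x$. By Theorem \ref{t-soule}, it yields a homomorphism $H\to\Z_p$ whose value on $\nu(z)$ has finite valuation $e_p'$, with $e'_p=0$ for almost all $p$. Since $H/p^kH$ injects into $H^1(F,W_k)$, the class $\nu_k(z)$ has order at least $p^{k-e_p'}$.

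The kernel of restriction to $\Gal_{F(\mu_\infty)}$ is $H^1(\Gal(F(\mu_\infty)/F),W_k)$. This Galois group is abelian, so the kernel is killed by $\kappa(\sigma)^{m+1}-1$ for every $\sigma\in\Gal_F$. As $\kappa$ has open image, we can choose $\sigma$ so that this number has finite $p$-adic valuation $e_p''$, with $e''_p=0$ for almost all $p$. Take $e_p=e_p'+e_p''$.
\end{proof}

\section{Auxiliary primes}\label{s-primes}

\subsection{Introduction}
We now choose primes $\q$ at which $z$ survives. We will use several such primes at once, and a cover of degree divisible by $\ell$ can destroy $\ell$-torsion. So we also need to control the degrees of the covers that we introduce.

\subsection{Choosing the primes}
Fix integers $N'\leq N$ and a class $z\in H_{2m+1}(\GL_{N'}(R))$ with $\reg(z)\neq0$. Write $z_\q$ for its image in $H_{2m+1}(\GL_{N'}(\F_\q))$.

The image of $\kappa$ contains a product $\prod_\ell V_\ell$ of open subgroups $V_\ell\subset\Z_\ell^\times$, with $V_\ell=\Z_\ell^\times$ for almost all $\ell$. Let $k_\ell\geq1$ be least such that $1+\ell^{k_\ell}\Z_\ell\subset V_\ell$. Then $k_2\geq2$, since $\sqrt{-1}\in F$. Choose $u_\ell\in V_\ell$ of infinite order, and take it to be a primitive root modulo $\ell$ whenever $V_\ell=\Z_\ell^\times$. Put
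\[ g_\ell=v_\ell\Big(\prod_{i=1}^N(u_\ell^i-1)\Big). \]

\begin{defn}
A prime $p$ is \textbf{good} if $p>N+1$, $V_p=\Z_p^\times$, and $e_p=0$.
\end{defn}

Almost all primes are good, and a good prime has $k_p=1$ and $g_p=0$.

\begin{lem}\label{l-ceb}
Let $\Sigma$ be a finite set of primes, $p\in\Sigma$, and $k\geq k_p$. There are infinitely many primes $\q$ of $R$, not lying above $\Sigma$, such that
\begin{enumerate}
\item $v_p(q-1)=k$;
\item $\nu_k(z_\q)$ has order at least $p^{k-e_p}$;
\item $v_\ell(\#\GL_N(\F_\q))=g_\ell$ for each $\ell\in\Sigma$ other than $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\sigma_0\in\Gal_F$ such that $\kappa(\sigma_0)$ has component $1+p^k$ at $p$ and $u_\ell$ at each $\ell\neq p$. The class $\nu_k(z)$ restricts to a homomorphism $\phi:\Gal_{F(\mu_{p^k})}\to W_k$. By Proposition \ref{p-global}, there is $\sigma_1\in\Gal_{F(\mu_\infty)}$ such that $\phi(\sigma_1)$ has order at least $p^{k-e_p}$. Then $\phi(\sigma)$ has order at least $p^{k-e_p}$ for $\sigma=\sigma_0$ or for $\sigma=\sigma_0\sigma_1$. In either case $\kappa(\sigma)=\kappa(\sigma_0)$.

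Let $L$ be obtained from the fixed field of $\ker\phi$ by adjoining the roots of unity of order $p^{k+1}\prod_{\ell\in\Sigma,\,\ell\neq p}\ell^{g_\ell+1}$. This is a finite Galois extension of $F$. Take any $\q$, unramified in $L$ and not above $\Sigma$, whose Frobenius is conjugate to $\sigma$. Conditions (1) and (3) follow from the value of $\kappa(\sigma)$. By functoriality $\nu_k(z_\q)$ is $\phi(\Frob_\q)$, which is a unit multiple of $\phi(\sigma)$. This gives (2).
\end{proof}

\subsection{Diagonalizable subgroups}
The following lemma will provide a substitute for $\Gamma_0(\q)$.

\begin{lem}\label{l-diag}
Suppose that $p\mid q-1$, and that $4\mid q-1$ if $p=2$. Then every $p$-subgroup $P$ of $\GL_N(\F_\q)$ has a subgroup of index dividing $N!$ which is diagonalizable over $\F_\q$.
\end{lem}
\begin{proof}
The hypothesis gives $v_p(q^i-1)=v_p(q-1)+v_p(i)$. So the group of monomial matrices, which has order $(q-1)^NN!$, contains a Sylow $p$-subgroup of $\GL_N(\F_\q)$. Conjugate $P$ into it, and intersect with the diagonal matrices.
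\end{proof}

\section{Torsion in the case $X=\HH^3$}\label{s-sl2}

\subsection{Introduction}
We begin with closed 3-manifolds and one auxiliary prime, where the covers are explicit. The following lemma, used here and in general, turns a non-zero cup product into a cyclic summand.

\begin{lem}\label{l-summand}
Let $H$ be a finitely generated abelian group, and let $k>c\geq0$. Suppose that $x\in H$ has finite order not divisible by $p^{k+1}$, and that for some homomorphism $\varphi:H\to\Z/p^k$ the element $\varphi(x)$ has order at least $p^{k-c}$. Then $H$ has a direct summand $\Z/p^b$ with $|b-k|\leq c$.
\end{lem}
\begin{proof}
Write $H$ as a sum of infinite cyclic groups and cyclic groups of prime power order. Only the components of $x$ in summands of $p$-power order contribute to $\varphi(x)$. So for one such summand $\Z/p^b$, the component $x'$ of $x$ has $\varphi(x')$ of order at least $p^{k-c}$. Hence $b\geq k-c$. If $b>k$, then $p^kx'=0$ implies that $x'$ is divisible by $p^{b-k}$. The same is then true of $\varphi(x')$, which forces $b-k\leq c$.
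\end{proof}

\subsection{Level $\Gamma_0(\q)$}
Let $\Gamma\subset\SL_2(R)$ be a torsion-free cocompact lattice in $\SL_2(\C)$, and let $M=\Gamma\backslash\HH^3$. Put
\[ M_0(\q)=\Gamma\backslash(\HH^3\times\mathbb P^1(\F_\q)). \]
This cover has degree $q+1$. It equals $\Gamma_0(\q)\backslash\HH^3$ when $\Gamma$ surjects onto $\SL_2(\F_\q)$.

\begin{thm}\label{t-sl2}
For all but finitely many $p$, there is a set of primes $\q$ of density $1/p$ for which $p\mid q-1$ and $\Z/p^{v_p(q-1)}$ is a direct summand of $H_1(M_0(\q))$. For every $C$, the primes $\q$ for which the order of the torsion subgroup of $H_1(M_0(\q))$ has at most $C$ distinct prime factors have density zero.
\end{thm}
\begin{proof}
Take $m=1$ and $N=N'=2$, and let $z$ be the image of $[M]$. Evaluating \eqref{e-omega} on the Pauli matrices shows that $\omega$ restricts to a non-zero multiple of the volume form of $\HH^3$. So $\reg(z)\neq0$.

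For a good prime $p$, let $Q_p$ be the set of $\q$ such that $p\mid q-1$ and $\nu_1(z_\q)\neq0$. Let $\q\in Q_p$ and $k=v_p(q-1)$. The image of $[M_0(\q)]$ in $H_3(\GL_2(\F_\q))$ is $(q+1)z_\q$, and $\nu_k$ sends this class to a generator of $\Z/p^k$. On each component of $M_0(\q)$, the representation modulo $\q$ is an extension of characters. By Lemma \ref{l-local}, there are a component $M'$ and a character $\chi$ of $\pi_1M'$ such that $\langle s_\chi\cup t_\chi,[M']\rangle$ generates $\Z/p^k$. Apply Lemma \ref{l-summand} with $x=t_\chi$, $\varphi=\langle s_\chi\cup\,\cdot\,,[M']\rangle$, and $c=0$. It shows that $\Z/p^k$ is a summand of $H^2(M')\cong H_1(M')$.

Let $\Sigma$ be a finite set of good primes. Cocycles representing the classes $\nu_1(z)$, together with $\kappa$, give a homomorphism
\[ \Gal_F\to\prod_{p\in\Sigma}\big(\mu_p^{\otimes2}\rtimes\F_p^\times\big). \]
The character $\kappa$ maps onto $\prod\F_p^\times$. By Proposition \ref{p-global}, $\Gal_{F(\mu_\infty)}$ maps onto each $\mu_p^{\otimes2}$, and hence onto their product, since their orders are coprime. So the homomorphism is surjective. The set $Q_p$ corresponds to the $p-1$ non-zero elements of $\mu_p^{\otimes2}$, in a factor of order $p(p-1)$. By the \v Cebotarev theorem, the sets $Q_p$ are independent and have densities $1/p$. Since $\sum1/p$ diverges, the density of the primes lying in at most $C$ of the sets $Q_p$, $p\in\Sigma$, tends to zero as $\Sigma$ grows.
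\end{proof}

\section{Torsion in general}\label{s-general}

\subsection{Introduction}
This section proves a statement about finite complexes. It allows a boundary, which we need for cusps, and it allows the cycle to lie on a second complex, which we need for totally geodesic submanifolds.

\subsection{Axioms}
Let $Y$ be a connected finite complex, and $\rho:\pi_1Y\to\GL_N(R)$ a representation. Let $Z$ be a connected finite complex with a subcomplex $\partial Z$, possibly empty, whose components are denoted $T_i$. Fix a map $f:Z\to Y$ and a class $w\in H_{2m+1}(Z,\partial Z)$. Put $\Lambda=\pi_1Z$, and write $\rho$ also for the resulting representation of $\Lambda$. We make three assumptions, of which the first two are as follows.
\begin{enumerate}
\item[(A1)] The representation $\rho$ of $\Lambda$ is block diagonal, with first block $\rho':\Lambda\to\GL_{N'}(R)$. We allow $N'=N$.
\item[(A2)] Each group $\rho(\pi_1T_i)$ consists of unipotent matrices.
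\end{enumerate}
Let $\q\nmid p$. By (A2), the image $U_i$ of $\pi_1T_i$ in $\GL_N(\F_\q)$ has order prime to $p$. Form $Z^+$ by attaching to $Z$ the mapping cylinders of the maps $T_i\to BU_i$. Then $\pi_1Z^+$ is a quotient of $\Lambda$, and the reductions $\rho_\q$ and $\rho_\q'$ factor through it. The spaces $BU_i$ have no $\Z_{(p)}$-homology in positive degree, so
\[ H_{2m+1}(Z^+,\Z_{(p)})\cong H_{2m+1}(Z,\partial Z;\Z_{(p)}). \]
Let $w^+$ correspond to $w$. The third assumption is:
\begin{enumerate}
\item[(A3)] There are a class $z\in H_{2m+1}(\GL_{N'}(R))$ with $\reg(z)\neq0$ and an integer $a$ such that, for all $p$ and all $\q\nmid p$,
\[ z_\q=a\,(\rho'_\q)_*w^+\quad\text{in }H_{2m+1}(\GL_{N'}(\F_\q),\Z_{(p)}). \]
\end{enumerate}

\begin{rmk}\label{r-closed}
If $\partial Z$ is empty and $\reg(\rho'_*w)\neq0$, then (A2) and (A3) hold, with $z=\rho'_*w$ and $a=1$.
\end{rmk}

\subsection{The axiomatized theorem}

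\begin{thm}\label{t-ax}
Assume (A1)--(A3), and let $A$ be a finite abelian group. Then there is a connected cover $Y'\to Y$, whose fundamental group contains the kernel of $\rho$ modulo a non-zero ideal, such that:
\begin{enumerate}
\item $A$ embeds in $H^{2j}(Y')$ for $1\leq j\leq m$;
\item more generally, if $w=f^*y\cap w_0$ with $y\in H^d(Y)$ and $w_0\in H_{2m+1+d}(Z,\partial Z)$, then $A$ embeds in $H^{d+2j}(Y')$ for $1\leq j\leq m$.
\end{enumerate}
If $A$ is cyclic and all primes dividing $\#A$ are good, then $Y'$ can be chosen so that $A$ is a direct summand of each of these groups.
\end{thm}

\begin{proof}
Part (1) is the case $y=1$ of part (2). Let $\Sigma$ be the set of primes dividing $\#A$, and choose $r$ and $h$ so that $A$ embeds in $\prod_{p\in\Sigma}(\Z/p^h)^r$. For $p\in\Sigma$ put
\[ c_p=e_p+r\,v_p(N!)+r\,\#\Sigma\,g_p. \]
Choose integers $k(p,1)<\dots<k(p,r)$, all greater than $h+c_p+k_p$, with consecutive differences greater than $2c_p$. By Lemma \ref{l-ceb}, choose distinct primes $\q(p,\alpha)$, for $p\in\Sigma$ and $1\leq\alpha\leq r$, satisfying its conclusions with $k=k(p,\alpha)$.

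\textit{The cover.} For each $p\in\Sigma$, let $P_p$ be a Sylow $p$-subgroup of the image of $\Lambda$ in $\prod_\alpha\GL_N(\F_{\q(p,\alpha)})$. By Lemma \ref{l-diag}, the projection of $P_p$ to the factor $\alpha$ has a diagonalizable subgroup $\Delta_{p,\alpha}$ of index dividing $N!$. Let $Y'$ correspond to the subgroup
\[ \{\gamma\in\pi_1Y:\ \rho_{\q(p,\alpha)}(\gamma)\in\Delta_{p,\alpha}\text{ for all }p,\alpha\}. \]
Let $\Lambda'$ be the preimage of this subgroup in $\Lambda$, and $Z'\to Z$ the corresponding cover. Then $f$ lifts to $f':Z'\to Y'$.

We claim that
\begin{equation}\label{e-degree}
v_p([\Lambda:\Lambda'])\leq c_p-e_p\qquad\text{for }p\in\Sigma.
\end{equation}
Let $\Lambda_p\subset\Lambda$ be defined by the conditions at the $r$ primes $\q(p,\alpha)$ alone. It contains the preimage of $P_p\cap\prod_\alpha\Delta_{p,\alpha}$, so $v_p([\Lambda:\Lambda_p])\leq r\,v_p(N!)$. The index $[\Lambda_p:\Lambda']$ divides the product of the orders of the groups $\GL_N(\F_{\q(\ell,\alpha)})$ with $\ell\neq p$. By Lemma \ref{l-ceb}(3), this product has $p$-adic valuation at most $r\,\#\Sigma\,g_p$. This proves \eqref{e-degree}.

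\textit{The class at one prime.} Fix $p$ and $\alpha$, and write $\q$, $k$, $\Delta$ for $\q(p,\alpha)$, $k(p,\alpha)$, $\Delta_{p,\alpha}$. Form $Z^+$ using $\q$. Let $Z_1^+\to Z^+$ be the connected cover corresponding to the preimage of $\Delta$, and let $d_1$ be its degree. It restricts to a connected cover $Z_1\to Z$, through which $Z'\to Z$ factors. Let $w_1^+$, $w_1$, $w'$ be the transfers of $w^+$ or $w$ to $Z_1^+$, $Z_1$, $Z'$. By (A3),
\[ a\,\nu_k\big((\rho'_\q)_*w_1^+\big)=d_1\,\nu_k(z_\q). \]
So $\nu_k((\rho'_\q)_*w_1^+)$ has order at least $p^{k-e_p-v_p(d_1)}$. The group $\Delta$ is block diagonal and diagonalizable, so its first block is a sum of characters. By Lemma \ref{l-local}, there is a character $\chi:\Delta\to\F_\q^\times$ such that $\langle s_\chi\cup t_\chi^m,w_1^+\rangle\in\Z/p^k$ has order at least $p^{k-e_p-v_p(d_1)}$.

The class $s_\chi$ modulo $p^k$ vanishes on the preimage of $\bigsqcup BU_i$, whose components have finite fundamental groups of order prime to $p$. By excision it comes from a relative class $\ol s\in H^1(Z_1,\partial Z_1;\Z/p^k)$, and
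\[ \langle\ol s\cup t_\chi^m,w_1\rangle=\langle s_\chi\cup t_\chi^m,w_1^+\rangle. \]
Pulling back to $Z'$ multiplies this number by $[\Lambda:\Lambda']/d_1$. By \eqref{e-degree},
\begin{equation}\label{e-order}
\langle\ol s\cup t_\chi^m,w'\rangle\in\Z/p^k\quad\text{has order at least }p^{k-c_p}.
\end{equation}

\textit{The summands.} Since $\rho_\q$ maps $\pi_1Y'$ to $\Delta$, the class $t_\chi$ is defined on $Y'$. Let $y$ and $w_0$ be as in (2), let $w_0'$ be the transfer of $w_0$ to $Z'$, and let $1\leq j\leq m$. Define
\[ \varphi:H^{d+2j}(Y')\to\Z/p^k,\qquad\varphi(x)=\langle\ol s\cup f'^*(t_\chi^{m-j}\cup x),w_0'\rangle. \]
The class $x=t_\chi^j\cup y$ is killed by $q-1$, and $v_p(q-1)=k$. Up to sign, $\varphi(x)$ is the number in \eqref{e-order}. By Lemma \ref{l-summand}, the group $H^{d+2j}(Y')$ has a summand $\Z/p^b$ with $|b-k(p,\alpha)|\leq c_p$.

Now let $\alpha$ vary. By the choice of the $k(p,\alpha)$, the $r$ exponents $b$ obtained in this way are distinct and greater than $h$. So all $r$ cyclic groups occur in the primary decomposition of $H^{d+2j}(Y')$, which therefore contains $(\Z/p^h)^r$. This holds for every $p\in\Sigma$, so $A$ embeds.

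Finally, suppose that $A$ is cyclic and that $\Sigma$ consists of good primes. Take $r=1$, so that $c_p=0$, and run the same argument with $k(p,1)=v_p(\#A)$. It gives a summand $\Z/p^{v_p(\#A)}$ for each $p\in\Sigma$, and hence a summand $A$.
\end{proof}

\section{Locally symmetric spaces}\label{s-symm}

\subsection{Introduction}
Let $X$, $G$, $M$ be as in Section \ref{s-notation}, and let $\Gamma$ be as in Lemma \ref{l-neat}. We check the axioms for $\Gamma\backslash X$, taking for $\rho$ the restriction of an algebraic representation of $G$. The covers given by Theorem \ref{t-ax} are then congruence covers of $M$.

\subsection{Invariant forms}
Let $\theta$ be the Cartan involution, and $\g=\mathfrak k\oplus\p$ the Cartan decomposition. Given an algebraic representation $\tau:G\to\GL_N$, choose a Hermitian metric for which $\tau(K)$ is unitary and $d\tau(\p)$ is Hermitian. Then $\tau$ induces an equivariant map $X\to\GL_N(\C)/U(N)$. The pullback of $\omega$ is a $G(\R)$-invariant $(2m+1)$-form $\omega_\tau$ on $X$. The following criterion is classical.

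\begin{lem}\label{l-form}
Suppose that $\theta$ acts non-trivially on the space of invariant polynomials of degree $m+1$ on $\g_\C$, modulo decomposables. Then $\omega_\tau\neq0$ for some $\tau$.
\end{lem}
\begin{proof}
Let $G_u$ be the compact form of $G$, with Lie algebra $\mathfrak k\oplus\sqrt{-1}\,\p$. Composing \eqref{e-omega} with $d\tau$ gives a complex-valued bi-invariant form $x_\tau$ on $G_u$. It is a non-zero multiple of the transgression of the polynomial $\tr(d\tau(\xi)^{m+1})$. These polynomials span the invariants of degree $m+1$, and transgression identifies indecomposable invariants with primitive cohomology classes of $G_u$ \cite[Ch.~VI]{ghv}. So $\theta^*x_\tau\neq x_\tau$ in cohomology for some $\tau$.

The map $g\mapsto g\,\theta(g)^{-1}$ pulls the primitive class $x_\tau$ back to $x_\tau-\theta^*x_\tau$. This map factors through $G_u/K$, so the pullback of $x_\tau$ to $G_u/K$ is non-zero. That pullback is $G_u$-invariant, and at the base point it is $2^{2m+1}$ times the restriction of $x_\tau$ to $\sqrt{-1}\,\p$. Hence this restriction is non-zero, which means that $\omega_\tau\neq0$.
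\end{proof}

\begin{rmk}\label{r-forms}
For $G=\Spin(2a+1,2b+1)$, the involution $\theta$ changes the sign of the Pfaffian, so the lemma applies with $m=a+b$. In particular, on $\HH^{2m+1}$ some $\omega_\tau$ is a non-zero multiple of the volume form. One can take a half-spin representation, as in \cite{gon}. For $G(\R)=\SL_n(\R)$ the lemma applies to every even $m\leq n-1$, and for $G(\R)=\SL_n(\C)$ to every $m\leq n-1$.
\end{rmk}

\subsection{Closed manifolds}

\begin{prop}\label{p-closed}
Suppose that $M$ is closed and that $\omega_\tau\neq0$ in degree $2m+1$. Then (A1)--(A3) hold with $Y=Z=\Gamma\backslash X$, $\rho=\rho'=\tau|_\Gamma$, and any $w$ such that $\int_w\omega_\tau\neq0$. Such a class $w$ exists.
\end{prop}
\begin{proof}
An invariant form is harmonic, so $\omega_\tau$ is not exact on the closed manifold $\Gamma\backslash X$. Thus $w$ exists. Since $\reg(\rho_*w)=\int_w\omega_\tau$, Remark \ref{r-closed} applies.
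\end{proof}

\subsection{Cusps}
Now let $M$ be a non-compact hyperbolic manifold of finite volume and dimension $n=2m+1$. Choose $\tau$ so that $\omega_\tau$ is a non-zero multiple of the volume form. Let $Z$ be the compact manifold obtained from $\Gamma\backslash\HH^n$ by removing small disjoint cusp neighborhoods. Its boundary components $T_i$ are tori.

\begin{prop}\label{p-cusp}
After enlarging $F$ and $R$, assumptions (A1)--(A3) hold with $Y=Z$, $\rho=\rho'=\tau|_\Gamma$, and $w=[Z,\partial Z]$.
\end{prop}
\begin{proof}
Only (A3) needs proof. We will close up each cusp using a dilation.

Let $\Pi_i=\pi_1T_i\subset\Gamma$. Consider the equations $\delta u\delta^{-1}=u^2$, where $u$ runs over a set of generators of $\Pi_i$. They have real algebraic coefficients, and a dilation gives a solution $\delta\in G(\R)$. So they have a solution $\delta_i\in G(\ol\Q\cap\R)$. Enlarge $F$ and $R$ so that $\tau(\delta_i)\in\GL_N(R)$. In suitable upper half-space coordinates, $\Pi_i$ is a lattice of translations of $\R^{n-1}$, the element $\delta_i$ acts as multiplication by $2$, and $T_i=\R^{n-1}/\Pi_i$ lies at height $2$.

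Form the mapping torus
\[ C_i=(T_i\times[1,2])\big/\big((x,1)\sim(2x,2)\big), \]
and let $\wh Z$ be obtained by gluing each $C_i$ to $Z$ along $T_i\times\{2\}$. The identification in $C_i$ is made by the isometry $\delta_i$. So the inclusion of $\Gamma$ extends to a homomorphism $\pi_1\wh Z\to G(\R)$. There is an equivariant map from the universal cover of $\wh Z$ to $\HH^n$ which is given by the usual coordinates on $Z$ and on each $T_i\times[1,2]$. Orient these pieces using $\HH^n$.

The map $x\mapsto2x$ has degree $2^{n-1}$ on $T_i$, so the boundary of $[T_i\times[1,2]]$ in $C_i$ is $(1-2^{n-1})[T_i]$. Therefore
\[ \wh w=(2^{n-1}-1)[Z]+\sum_i[T_i\times[1,2]] \]
is a cycle on $\wh Z$. Let $z$ be its image in $H_n(\GL_N(R))$. Every term of $\wh w$ has positive volume, so $\reg(z)\neq0$.

Let $\q\nmid p$, and let $E_i\subset\GL_N(\F_\q)$ be generated by $U_i$ and the image of $\delta_i$. Then $U_i$ is normal in $E_i$. Glue each $BE_i$ to $Z^+$ along $BU_i$, and call the result $\wh Z^+$. The map $\wh Z\to B\GL_N(\F_\q)$ factors through $\wh Z^+$. Since the $BU_i$ are $\Z_{(p)}$-acyclic,
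\[ H_n(\wh Z^+,\Z_{(p)})\cong H_n(Z^+,\Z_{(p)})\oplus\bigoplus_iH_n(BE_i,BU_i;\Z_{(p)}). \]
The first component of $\wh w$ is $(2^{n-1}-1)w^+$. The other components come from $H_n(C_i,T_i)$. Because $U_i$ has order prime to $p$,
\[ H_n(BE_i,BU_i;\Z_{(p)})\cong H_n(B(E_i/U_i),\mathrm{pt};\Z_{(p)}). \]
The map from $(C_i,T_i)$ to $(B(E_i/U_i),\mathrm{pt})$ factors, up to homotopy, through the projection to $(S^1,\mathrm{pt})$. As $n\geq3$, these components vanish. So (A3) holds with $a=2^{n-1}-1$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Write $n=2m+1$, and choose $\tau$ as in Remark \ref{r-forms}. The axioms hold by Proposition \ref{p-closed} if $M$ is closed, and by Proposition \ref{p-cusp} otherwise. In both cases $Y$ is a deformation retract of $\Gamma\backslash\HH^n$. Theorem \ref{t-ax} gives a congruence cover $M'$ such that $A$ embeds in $H^{2j}(M')$ for $1\leq j\leq m$. Hence $A$ embeds in $H_i(M')$ for $i=1,3,\dots,n-2$. For the last assertion, let $D$ be the product of the primes which are not good.
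\end{proof}

\begin{rmk}
The same proof applies whenever Proposition \ref{p-closed} does. For example, a closed quotient of $\SL_n(\C)/\mathrm{SU}(n)$ has a congruence cover such that $A$ embeds in each of $H_1,H_3,\dots,H_{2n-3}$.
\end{rmk}

\section{Two examples}\label{s-example}

The first example uses part (2) of Theorem \ref{t-ax}.

\begin{cor}\label{c-def}
Let $M$ be a closed $n$-manifold covered by an irreducible symmetric space of non-compact type and deficiency $1$, and let $A$ be a finite abelian group. Then there is a congruence cover $M'$ such that $A$ embeds in $H_i(M')$ for every odd $i\leq n-2$.
\end{cor}
\begin{proof}
The group $G(\R)$ is $\SL_3(\R)$ or $\Spin(2a+1,2b+1)$ with $a\geq b\geq0$ and $a\geq1$; see \cite{bv}. For $\SL_3(\R)$ we have $n=5$, and we apply Proposition \ref{p-closed} with $m=2$. The case $b=0$ is Theorem \ref{mainthm}.

Suppose that $b\geq1$, and put $m=a+b\geq2$, so that $n=4ab+2m+1$. The algebra of invariant forms on $X$ is the cohomology of the compact dual, an oriented real Grassmannian. By \cite[Ch.~XI]{ghv}, this is the tensor product of two algebras. One is an exterior algebra on a class of degree $2m+1$. The other is generated by the Pontryagin classes of the tautological bundles, and it is the cohomology of the Grassmannian of $a$-planes in $\C^{a+b}$ with degrees doubled. By Remark \ref{r-forms}, we may take some $\omega_\tau$ as the exterior generator.

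Let $y\in H^4(\Gamma\backslash X)$ be the first Pontryagin class of the tautological bundle of rank $2a+1$. Up to sign it corresponds to the hyperplane class of the complex Grassmannian. So $\omega_\tau\cup y^{ab}$ is a non-zero multiple of the volume class, and Proposition \ref{p-closed} applies to $w=y^{ab}\cap[\Gamma\backslash X]$. For $0\leq i\leq ab$ we have
\[ w=y^i\cap\big(y^{ab-i}\cap[\Gamma\backslash X]\big). \]
By Theorem \ref{t-ax}, there is one cover $M'$ such that $A$ embeds in $H^{4i+2j}(M')$ for all $0\leq i\leq ab$ and $1\leq j\leq m$. Since $m\geq2$, these are all the even degrees from $2$ to $n-1$.
\end{proof}

In the second example the forms $\omega_\tau$ all vanish on $X$, and we use a submanifold instead. Every closed arithmetic hyperbolic manifold of even dimension $n\geq 4$ is defined by a quadratic form, and so satisfies the hypothesis.

\begin{cor}\label{c-even}
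Let $M$ be a closed hyperbolic manifold of even dimension $n\geq4$ which contains an immersed closed totally geodesic hypersurface, and let $A$ be a finite abelian group. Then there is a congruence cover $M'$ such that $A$ embeds in $H_i(M')$ for every $i$ with $1\leq i\leq n-2$.
\end{cor}
\begin{proof}
Write $n-1=2m+1$, and let $Y=\Gamma\backslash\HH^n$. By hypothesis there is a subgroup $H\cong\Spin(n-1,1)$ of $G_\R$ such that $\Lambda=\Gamma\cap H(\R)$ is a cocompact lattice in $H(\R)$. Let $Z=\Lambda\backslash\HH^{n-1}$, with its natural map to $Y$, and let $w=[Z]$.

Choose a representation $\tau'$ of $H$ such that $\omega_{\tau'}$ is a non-zero multiple of the volume form of $\HH^{n-1}$. Since $H$ is reductive, $\tau'$ is a direct summand of the restriction of some representation $\tau$ of $G$. The representation $\tau|_\Lambda$ is defined over $\ol\Q$, and it is semisimple by the Borel density theorem. So it decomposes over $\ol\Q$ as it does over $\C$. After changing basis and enlarging $F$ and $R$, assumption (A1) holds for $\rho=\tau|_\Gamma$, with $\rho'$ conjugate over $\C$ to $\tau'|_\Lambda$. Then $\reg(\rho'_*w)\neq0$, and Remark \ref{r-closed} gives (A2) and (A3).

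By Theorem \ref{t-ax}, there is a congruence cover $M'$ such that $A$ embeds in $H^{2j}(M')$ for $2\leq2j\leq n-2$. Hence $A$ embeds in $H_{2j-1}(M')$, and by Poincar\'e duality it embeds in $H_{n-2j}(M')$. Together these give every degree from $1$ to $n-2$.
\end{proof}

\end{document}
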